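# Absence of Prewetting Transitions of Any Finite Order on Random Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine what remains of a prewetting transition when the substrate carries random defects. For the interface model of an adsorbed film, with unbounded thickness and a general binding potential, we prove that the isotherm is infinitely differentiable at every temperature and every pressure below saturation. This holds however weak or dilute the defects are. In this model, a steep rise in coverage is therefore not a transition of any finite order. For an atomistic Lennard-Jones model with random vacancies, we prove the weaker statement that the coverage has no jump.

## 1. Introduction

A film adsorbed on a uniform, weakly attractive surface can jump from thin to thick at a pressure below saturation [1,2]. Real surfaces have defects, and the interpretation of measured isotherms depends on what these do to the jump.

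Curtarolo et al. [3] examined this question by simulating Ne on Mg surfaces with adatoms and pits. They reported that the first order transition disappears, although a very steep "quasi-transition" may remain. They left open whether this remnant is singular, that is, a transition of higher order.

The general theory of quenched disorder does not answer that question. The Imry–Ma argument [4], made rigorous by Aizenman and Wehr [5], excludes a jump in the quantity conjugate to the disorder in two dimensions. Dario, Harel and Peled [6] showed that averaged boundary effects decay at least as an inverse power of the iterated logarithm of the system size. Both results leave room for a critical point.

More is known for the random field Ising model, which has been used as a two-state picture of prewetting [7]. After bounds by Chatterjee [8] and by Aizenman and Peled [9], exponential decay was proved for Gaussian fields by Ding and Xia [10] and by Aizenman, Harel and Peled [11]. These proofs use the two-valued nature of the spin: a loop on which two ordered samples disagree imposes the extreme boundary conditions inside it. This fails for a film, where two samples can differ slightly and at any height.

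This paper proves exponential decay, and with it smoothness of the isotherm, for films of continuous or discrete unbounded thickness. The defect distribution may also be discrete. To our knowledge, no result of this kind has been published for such models. We use the cluster representation of Sheffield [12], the line tension relations of Refs. [9,11], and the insight of Ref. [10] that the Imry–Ma balance can be tipped by showing that influence does not travel along straight lines. The new step is a construction of long, inexpensive barriers to that influence from the film's own response to local changes of the substrate.

Section 2 defines the model and the tools. Section 3 contains the theorems and their proofs, and Section 4 describes their limits.

## 2. Geometry and method

The substrate is divided into patches $x\in\mathbb Z^2$, and $z_x\ge0$ is the film thickness above patch $x$. With energies in units of $k_BT$, the statistical weight is that of the usual interface model [13]:

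$$
\exp\Big\{-\sum_{\langle xy\rangle}V(z_x-z_y)-\delta\sum_x z_x+\sum_x u(\xi_x,z_x)\Big\}\prod_x\lambda(dz_x). \tag{1}
$$

The first sum runs over nearest neighbors, and $\delta>0$ is proportional to the undersaturation $\mu_{\rm sat}-\mu$. The measure $\lambda(dz)=e^{-W(z)}dz$, or its analogue for an integer number of layers, contains the binding potential $W$. We make three assumptions.

1. $V$ is even and convex, and $V(t)-J|t|$ is bounded for some $J>0$.
2. $0<\int e^{-\delta z}\lambda(dz)<\infty$ for every $\delta>0$.
3. The real variables $\xi_x$ are independent and identically distributed, and $u$ is bounded and measurable. For $\xi'>\xi$, the difference $u(\xi',z)-u(\xi,z)$ is nondecreasing in $z$. For two independent values of $\xi$, with positive probability this difference is not $\lambda$-almost everywhere constant.

Examples of $V$ are $J|t|$ and the capillary energy $J\sqrt{1+t^2}$. If the thickness has a ceiling, as in Ref. [3], every even convex $V$ is allowed. The potential $W$ need only be bounded below, so it may have several wells and a van der Waals tail. Without defects, this class contains models with proven first order transitions [14].

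A typical defect term is $u=-\xi\varphi(z)$, with $\varphi$ bounded and decreasing. The variable $\xi$ may equal 1 on an arbitrarily small fraction of the patches and 0 elsewhere.

We write $\xi_x$ as a nondecreasing function of a standard Gaussian $g_x$, and use the notation $u(g_x,z)$. The substrate average is $\mathbb E$. Positive constants $c,C$ depend only on the model and on $\delta$. We write $K[r]$ for the set of sites within sup-distance $r$ of $K$, and $\zeta_K=|K|^{-1/2}\sum_{x\in K}g_x$.

**Boundary conditions.** A *region* is a finite union of squares of a fixed side $r_0>8J/\delta$. A bond to a boundary value $\tau$ has energy $V(z-\tau)-V(\tau)$, read as $-Jz$ when $\tau=\infty$. The signs $+$ and $-$ stand for $\tau=\infty$ and $\tau=0$.

In a row of $n\ge r_0$ sites,
$$z_1+z_n\le\sum_i|z_{i+1}-z_i|+\frac2{r_0}\sum_i z_i .$$
Applying this to rows and columns shows that the energy in a region $\Lambda$ lies between $\frac\delta2\sum z_x-C|\Lambda|$ and $C\sum z_x+C|\Lambda|$. All the measures are therefore normalizable. Conditioning outside one $r_0$-square gives, for every region, substrate and boundary condition,

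$$
c\,e^{-Cz}\lambda(dz)\le{\rm Prob}(z_x\in dz)\le C e^{-\delta z/2}\lambda(dz). \tag{2}
$$

**Monotonicity.** The weight is log-supermodular jointly in $(z,\tau,g)$. By the FKG theory [15], increasing functions of $z$ are positively correlated, and their averages increase with $\tau$ and $g$. Moreover, the logarithm $F$ of the partition function has nonnegative mixed second differences in $(\tau,g)$.

Put $G_\Lambda=F^+_\Lambda-F^-_\Lambda$. If $g$ is raised inside $\Lambda$, the resulting increment of $F$ in any larger region lies between the increments of $F_\Lambda^-$ and $F_\Lambda^+$. Thus increments of $G_\Lambda$ are nonnegative and decrease as $\Lambda$ grows.

For $K\subset\Lambda$, define the line tension
$$\mathcal T(K,\Lambda)=F^{++}+F^{--}-F^{+-}-F^{-+}.$$
It is computed in $\Lambda\setminus K$, the two signs referring to $K$ and to the exterior of $\Lambda$. The cross ratios of the partition function of $\Lambda\setminus K$ are at most $e^{\mathcal T}$, and positive mixtures preserve this bound. Hence $\mathcal T$ bounds every mixed difference of $F$ between a change in $K$ and a change outside $\Lambda$. In particular, the oscillation of $G_\Lambda$ as a function of $g_K$ is at most $\mathcal T(K,\Lambda)$, which does not depend on $g_K$.

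**Two films.** Let $P_{g,g'}$ describe two independent films: $z$ has boundary condition $+$ and substrate $g$, while $z'$ has boundary condition $-$ and substrate $g'$. Let $\overline z_x$ and $\underline z_x$ be the larger and smaller of the two heights at $x$. Given these, the signs of $z_x-z'_x$ form an Ising ferromagnet [12], with ties given fair signs. Equal signs on a bond gain a factor $e^{\kappa_{xy}}$, where

$$
\kappa_{xy}=V(\overline z_x-\underline z_y)+V(\underline z_x-\overline z_y)-V(\overline z_x-\overline z_y)-V(\underline z_x-\underline z_y)\ge0 .
$$

Open each bond with equal signs with probability $1-e^{-\kappa_{xy}}$, and call an open bond *positive* or *negative* according to its sign. Let $\mathcal D$ be the set of sites joined to the boundary by positive bonds.

By convexity, $\kappa_{xy}$ increases with $\overline z$ and decreases with $\underline z$. Positive bonds are therefore increasing in $z$ and decreasing in $z'$, and they satisfy the FKG inequality. Negative bonds have the opposite monotonicity.

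Under $P=P_{g,g}$ the Ising model has no field. The Edwards–Sokal coupling [16] then gives the analogues of the identities in Ref. [11]:

$$
\langle f(z_x)\rangle^+-\langle f(z_x)\rangle^-=E_P\big[f(z_x)-f(z'_x);\ x\in\mathcal D\big], \tag{3}
$$

$$
e^{-\mathcal T(K,\Lambda)}=P(\text{no positive path joins the two boundaries of }\Lambda\setminus K). \tag{4}
$$

Let $p_x^\Lambda=P(x\in\mathcal D)$, which decreases as $\Lambda$ grows. Let $p_x(r)$ be its value for $\Lambda=\{x\}[r]$, and put
$$m(r)=\mathbb E\,p_0(r).$$

By (2), $P(z_x\le z_x')\ge c$, so $p_x^\Lambda\le1-c$. For any set $\Sigma$ separating the two boundaries, (4) and FKG give

$$
\mathcal T(K,\Lambda)\le C\sum_{x\in\Sigma}p_x^{\Lambda\setminus K}. \tag{5}
$$

If $K$ is a square of side $r$ and $\Lambda\supset K[3r]$, averaging over concentric contours yields

$$
\mathcal T(K,\Lambda)\le\frac Cr\sum_{x\in K[2r]}p_x(r),\qquad \mathbb E\,\mathcal T(K,\Lambda)\le Cr\,m(r). \tag{6}
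$$

**The effect of one defect.** By assumption 3, there is a $t_0$ for which $f(z)=e^{u(t_0,z)-u(-t_0,z)}$ is nondecreasing and not constant. Raising $g_x$ from $-t_0$ to $t_0$ increases $G_\Lambda$ by $\log(\langle f\rangle^+/\langle f\rangle^-)$. By (2), (3) and FKG, this is at least $c\,p_x^\Lambda$. Since $u$ is bounded, changing $g_x$ alters $p_x^\Lambda$ by a bounded factor. Hence

$$
\mathbb E\big[G_\Lambda\,(g_x-\mathbb Eg_x)\big]\ge c\,\mathbb E\,p_x^\Lambda . \tag{7}
$$

This remains true if the Gaussians are given means in $[-1,1]$. When the means vanish on $K$, the oscillation bound gives

$$
c\,|K|^{-1/2}\sum_{x\in K}\mathbb E\,p_x^\Lambda\le\mathbb E[G_\Lambda\zeta_K]\le\mathbb E\,\mathcal T(K,\Lambda). \tag{8}
$$

For a power law $m$, the bounds (6) and (8) agree up to constants. This is the marginal Imry–Ma balance of two dimensions. We shall show that slow decay of $m$ would improve (6) by an arbitrarily large factor, contradicting (8).

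## 3. Results

**Theorem 1.** *Under assumptions 1–3, for every $\delta>0$ and $r\ge r_0$,*
$$
\mathbb E\Big[\langle z_0\rangle^+_{\{0\}[r]}-\langle z_0\rangle^-_{\{0\}[r]}\Big]\le Ce^{-cr},
$$
*with constants uniform on compact intervals of $\delta$. The Gibbs state is almost surely unique, and the isotherm $\delta\mapsto\mathbb E\langle z_0\rangle$ is infinitely differentiable on $(0,\infty)$.*

Our second result concerns the atomistic geometry of Ref. [3]. The adsorbed atoms move in a slit $0\le z\le H$. They interact through a Lennard-Jones potential with a hard core of arbitrarily small diameter. The substrate sites $(x,j)\in\mathbb Z^3$, $j\le j_0$, are occupied independently with probabilities $\pi_j$. Each occupied site exerts a Lennard-Jones potential on the fluid.

**Theorem 2.** *If $0<\pi_j<1$ for infinitely many $j$, the coverage in this model is a continuous function of the chemical potential at every temperature.*

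Theorem 1 requires five lemmas. The first adapts the argument of Ref. [9]. For a square $A$ of side $s$, put $\Lambda=A[20s]$. Let $\mathcal S=A[10s]\setminus A[9s]$, a ring made of 80 translates of $A$. Let $\mathbb E_t$ be the average when the Gaussians in $\mathcal S$ have mean $t$.

**Lemma 1.** *For $s\ge r_0$ and $1\le M\le s$, there are $t_-\in[-M/s,0]$ and $t_+\in[0,M/s]$ such that*
$$\mathbb E_{t_\pm}\mathcal T(A,\Lambda)\le Cs\,m(s)/M .$$
*Moreover, $m(21s)\le(1-c)\,m(s)$ for all large $s$.*

*Proof.* Average (5) over the contours in $\mathcal S$ and apply (7). For $|t|\le1$,
$$
\mathbb E_t\mathcal T(A,\Lambda)\le\frac Cs\sum_{x\in\mathcal S}\mathbb E_t\,p_x^{\Lambda\setminus A}\le\frac Cs\,\frac d{dt}\mathbb E_tG_{\Lambda\setminus A}.
$$
The total increase of $\mathbb E_tG_{\Lambda\setminus A}$ is at most $\mathbb E\mathcal T(\mathcal S,\Lambda\setminus A)$. By (5), with one contour on each side of $\mathcal S$, this is at most $Cs\,m(s)$. Integration in $t$ proves the first claim.

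Now let $Y_0=\sum_{x\in A}p_x(s)$ and $Y=Y_0-\sum_{x\in A}p_x^\Lambda$, so that $0\le Y\le Y_0$. For a large fixed $M$, (8) gives $\mathbb E_{t_+}Y\ge s^2m(s)/2$. The density $\rho$ of $\mathbb E_{t_+}$ relative to $\mathbb E$ has bounded second moment and is independent of $Y_0$. Thus
$$\mathbb E_{t_+}Y\le M'\,\mathbb EY+s^2m(s)\,\mathbb E[\rho;\rho>M'].$$
For large $M'$, this gives $\mathbb EY\ge cs^2m(s)$. On the other hand, $\mathbb EY\le s^2[m(s)-m(21s)]$. ∎

From here through Lemma 5, *scales* are the positive powers of a large even integer $L$, fixed in the next proof. We assume $m(L)>0$, since otherwise Lemma 5 is trivial. A scale $s$ is *regular* if
$$r^{5/4}m(r)\le(Ls)^{5/4}m(Ls)\quad\text{for all scales }r\le s .$$
For a regular scale, $m(s)\le Cm(21s)$.

Tile the plane by squares $a,b,\dots$ whose side is a scale $h$. Let $S_a$ add $1/h$ to each Gaussian in $a$, and put $\rho_a=e^{\zeta_a-1/2}$. For a quantity $f$ whose first index is $a$, define $\tilde f=\rho_a\cdot(f\circ S_a^{-1})$. The Gaussian shift formula reads

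$$
\mathbb E[f\cdot(k\circ S_a)]=\mathbb E[\tilde f\,k]. \tag{9}
$$

For scales $r\ge h$, put
$$Q_a(r)=G_{a[4r]}(S_ag)-G_{a[4r]}(g)\ge0 .$$

**Lemma 2.** *We have $\mathbb EQ_a(r)=\mathbb E\tilde Q_a(r)\le Ch\,m(r)$. If $s\ge h$ is regular, then the sums over an $s$-square of $p_x(s)$, of $hQ_a(s)$ and of $h\tilde Q_a(s)$ each have $L^4$ norm at most $Cs^2m(s)$.*

*Proof.* Let $K$ be an $r$-square tiled by the small squares. The variables $\rho_a-1$ are independent and centered. The oscillation bound and (6) give
$$
\sum_{a\subset K}\mathbb EQ_a(r)\le\mathbb E\Big[G_{K[3r]}\sum_{a\subset K}(\rho_a-1)\Big]\le C\,\frac rh\,r\,m(r).
$$
The first claim follows by stationarity and (9).

Let $Y(r)$ be any of the three sums, with $r$ in place of $s$. Its terms decrease with $r$ and have dependence range of order $r$. For independent nonnegative variables, Rosenthal's inequality [17] states that $\|\sum Y_i\|_4\le C[\sum\mathbb EY_i+(\sum\mathbb EY_i^4)^{1/4}]$. Splitting the $r$-squares into boundedly many independent classes, we obtain
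$$
\|Y(Lr)\|_4\le C_0\big(L^2\,\mathbb EY(r)+L^{1/2}\|Y(r)\|_4\big),
$$
with $C_0$ absolute. Fix $L\ge\max\{21,r_0,(2C_0)^4\}$. By regularity, $y(r)=r^{-3/4}\|Y(r)\|_4$ satisfies
$$y(Lr)\le\tfrac12y(r)+Cs^{5/4}m(s)\qquad(r<s).$$

For the first sum, start the iteration at $r=L$, where $y(L)\le Cm(L)$. For the other two, start at $r=h$. There $Q_a(h)\le\mathcal T(a,a[4h])$ and $\tilde Q_a(h)\le\rho_a\mathcal T(a,a[4h])$, the last two factors being independent. Equation (6) and the bound for the first sum supply the initial estimate. ∎

We next construct the barriers. For distinct $a,b$ inside a square $\Lambda'$, put
$$
T_{ab}=F(S_aS_bg)-F(S_ag)-F(S_bg)+F(g),\qquad F=F^-_{\Lambda'} .
$$
Call $(a,b)$ a *gate in* $\Lambda'$ if
$$T_{ab}\ge G_{\Lambda'}(S_ag)-G_{\Lambda'}(g)+1 .$$
The following lemma bounds the cost of keeping $\mathcal D$ out of a gate. The bound contains no factor for the gate's length.

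**Lemma 3.** *Let $(a,b)$ be a gate in $\Lambda'$, and let $\Omega\supset\Lambda'$ be a region. For the two films in $\Omega$, let $\mathcal E_{ab}$ be the event that some lattice path from $a$ to $b$ in $\Lambda'$ avoids $\mathcal D$. Then*
$$
P(\mathcal E_{ab})\ge e^{-I_{ab}-1},\qquad I_{ab}=G_\Omega(S_aS_bg)-G_\Omega(g).
$$

*Proof.* Put $g'=S_aS_bg$, and first consider $P_{g,g'}$ in $\Lambda'$. The Ising model of signs now has negative fields on $a\cup b$. Represent these by two auxiliary spins fixed at $-$, one coupled to $a$ and the other to $b$.

Reversing the first auxiliary spin exchanges $g$ and $g'$ on $a$. It preserves the weight of every bond configuration in which the two auxiliary spins are unconnected. The probability that they are unconnected is therefore at most
$$
e^{F^+(S_ag)+F^-(S_bg)-F^+(g)-F^-(g')}=e^{G_{\Lambda'}(S_ag)-G_{\Lambda'}(g)-T_{ab}}\le e^{-1}.
$$
Otherwise a negative path joins $a$ to $b$ in $\Lambda'$. The extreme boundary conditions on $\Lambda'$ make such a path least likely, and a negative path avoids $\mathcal D$. Hence $P_{g,g'}(\mathcal E_{ab})\ge1-e^{-1}$ in $\Omega$.

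To return to $P$, fix $\mathcal D$ together with its heights and bonds. Consider a bond from a site $x$ of $\mathcal D$, or of the boundary, to a site $y\in\Omega\setminus\mathcal D$. It is closed, and its weight is
$$
\phi(z_y)\,\phi(z_y')\,\min\{\chi(z_y),\chi(z_y')\},
$$
where $\phi(t)=e^{-V(z'_x-t)}$ and $\chi(t)=e^{-V(z_x-t)}/\phi(t)$. This kernel is positive semidefinite, and so is a product of such kernels. The integral $Y(g,g')$ over the remaining heights therefore satisfies
$$Y(g,g')^2\le Y(g,g)\,Y(g',g').$$
The factors $e^{u(g_x,z_x)+u(g'_x,z_x')}$ on $\mathcal D$ satisfy the same inequality, by assumption 3 and because $z_x>z_x'$ there.

Now integrate over the clusters belonging to $\mathcal E_{ab}$, apply the Cauchy–Schwarz inequality, and divide by the partition functions. This gives
$$
P_{g,g'}(\mathcal E_{ab})^2\le e^{I_{ab}}\,P_{g,g}(\mathcal E_{ab})\,P_{g',g'}(\mathcal E_{ab}).
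$$
Since $(1-e^{-1})^2>e^{-1}$, the lemma follows. ∎

Next we show that each regular scale $s$ supplies gates of length about $s$, with weight $h/s$ per small square. Thus $N$ scales supply a mean length of order $Nh$, while the total weight at each square stays bounded. Squares are identified with their centers when used as vectors.

**Lemma 4.** *For each $N$ there are a ratio $d/h$ and a threshold $t_N$ with the following property. Suppose that $[h,L^{10N}h)$ contains $N$ regular scales $s$, each with $s\,m(s)\ge t_N$. Then there are stationary weights $w_{ab}=\sum_sw^s_{ab}$, with $w_{ab}^s\ge0$, depending only on $g$ in $a[7d]$. They vanish unless $(a,b)$ is a gate in a square contained in $a[7d]$, and*
$$
\sum_bw_{ab}\le C,\qquad\sum_aw_{ab}\le C,\qquad\sum_a\tilde w_{ab}\le C. \tag{10}
$$
*For each of the $N$ scales and every unit vector $\nu$,*
$$
\mathbb E\sum_{b:\,(b-a)\cdot\nu\ge5s}w^s_{ab}\ge c\,\frac hs . \tag{11}
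$$
*The constants $c,C$ do not depend on $N$.*

*Proof.* Let $d\ge100L^{10N}h$ be a scale, to be chosen below. Fix one regular $s$ and an $s$-square $A$ tiled by small squares. Put $\Lambda'=A[5d]$ and $F=F^-_{\Lambda'}$.

*Step 1: the mean response.* For a function $\alpha$ of $g_A$ and a function $\varphi$ of $g_{\mathcal S}$, put
$$\mathcal B(\alpha,\varphi)=\mathbb E[F\,(\alpha-\mathbb E\alpha)(\varphi-\mathbb E\varphi)].$$
By supermodularity and FKG for $g$, this is nonnegative when both functions are nondecreasing. The mixed differences of $F$ are bounded by $\mathcal T(A,A[9s])$, which depends on neither set of variables. Hence

$$
|\mathcal B(\alpha,\varphi)|\le Cs\,m(s)\sqrt{{\rm Var}\,\alpha\;{\rm Var}\,\varphi}. \tag{12}
$$

Let $\Phi(t)=\mathbb E_t[F\zeta_A]$, and define $\Phi^\pm$ in the same way from $F^\pm_{A[20s]}$. Monotonicity gives $\Phi^-\le\Phi\le\Phi^+$, and both $\Phi^\pm$ are nondecreasing. By (8), regularity and Lemma 1, the gap $\Phi^+-\Phi^-$ is at least $cs\,m(s)$ at $t=0$ and at most $Cs\,m(s)/M$ at $t_\pm$. For a large fixed $M$, it follows that
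$$\Phi(t_+)-\Phi(t_-)\ge cs\,m(s).$$

The left side equals $\mathcal B(\zeta_A,\varphi)$, where $\varphi$ is the difference of the two Gaussian density ratios. This is a nondecreasing function of $\zeta_{\mathcal S}$. Truncating its argument to a large fixed interval causes a small error, by (12). The truncated function is Lipschitz, so subtracting it from $C\zeta_{\mathcal S}$ leaves a nondecreasing function. Thus $\mathcal B(\zeta_A,\zeta_{\mathcal S})\ge cs\,m(s)$. One of the 80 squares $B\subset\mathcal S$ then has $\mathcal B(\zeta_A,\zeta_B)\ge cs\,m(s)$.

In $\zeta_A=(h/s)\sum\zeta_a$, replace each $\zeta_a$ by $\max(\zeta_a,-M')$, and do the same in $B$. For a large fixed $M'$, the error is again small by (12). The function $C\rho_a-\max(\zeta_a,-M')$ is nondecreasing, and $\mathcal B(\rho_a,\rho_b)=\mathbb ET_{ab}$. With $q=s^2m(s)/h$, we conclude that

$$
\mathbb E\sum_{a\subset A,\ b\subset B}T_{ab}\ge c\,\frac sh\,q . \tag{13}
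$$

*Step 2: one scale.* Let $\mathcal Q_A=\sum_{a\subset A}Q_a(s)$, and define $\tilde{\mathcal Q}_A$ and $\mathcal Q_B$ likewise. By Lemma 2, each has $L^4$ norm at most $Cq$. The sets $A[4s]$ and $B[4s]$ are disjoint, so monotonicity gives
$$T_{ab}\le\min\{Q_a(s),Q_b(s)\},\qquad\tilde T_{ab}\le\tilde Q_a(s).$$

The function $\Delta=\sum_a[F(S_ag)-F(g)]$ has oscillation at most $\mathcal Q_A$ in $g_B$. Averaging over $g_B$ alone gives
$$
\mathbb E_{g_B}\sum_{a,b}T_{ab}=\mathbb E_{g_B}\Big[\Delta\sum_b(\rho_b-1)\Big]\le C\,\frac sh\,\mathcal Q_A . \tag{14}
$$
The same estimate holds with tildes on $T_{ab}$ and $\mathcal Q_A$. It also holds with $A$ and $B$ exchanged.

Put $\theta=\varepsilon q(h/s)^3$. Give the pair $(a,b)$ weight $T_{ab}/q$ if
$$
\max\{\mathcal Q_A,\ \mathcal Q_B,\ \tilde{\mathcal Q}_A\circ S_a\}\le M''q,\qquad T_{ab}\ge2\theta,\qquad Q_a(d)\le\theta,
$$
and weight zero otherwise. These conditions remove the following amounts from the left side of (13).

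- The first removes at most $C(s/h)q/M''^{\,3}$, by (9), (14) and the moment bounds.
- The second removes at most $2\varepsilon(s/h)q$.
- The third removes at most $CM''\varepsilon^{-1}(s/h)^3q\,m(d)/m(s)$ more, by Markov's inequality and Lemma 2.

Fix $M''$ large and $\varepsilon$ small. By Lemma 1, we can then choose $d/h$, depending on $N$, so that half of the lower bound (13) survives. For large $t_N$ we have $\theta\ge1$, so every retained pair is a gate in $\Lambda'$. The three sums in (10) are at most $M''$.

Add these weights over all positions of $A$ on the $h$-grid and over the four rotations of $B-A$, and multiply by $(h/s)^2$. The result is stationary. Its three sums are at most $C$, and by (14) they have means at most $Ch/s$. For any $\nu$, one of the rotations has
$$(b-a)\cdot\nu\ge\big(10/\sqrt2-\sqrt2\big)s>5s .$$
This gives (11) for a single scale.

*Step 3: combining scales.* Let $D_s(a)$ be the total of the three sums at the square $a$, taken over the scales larger than $s$. Summing a geometric series gives $\mathbb ED_s(a)\le Ch/s$.

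Delete $w^s_{ab}$ unless $D_s(a)$, $D_s(b)$ and $D_s(b)\circ S_a$ are all at most $M_1$. By stationarity, (9) and Markov's inequality, the mean weight lost per square is at most $Ch/(sM_1)$. Thus (11) survives for a large fixed $M_1$. In each sum in (10), the smallest contributing scale gives at most $C$, and all larger scales together give at most $M_1$. ∎

**Lemma 5.** *The sequence $\ell\,m(\ell)$ is bounded along the scales.*

*Proof.* Suppose that it is unbounded, and fix a large $N$. We shall choose ratios $r\ll h\ll d\ll R$, then a number $n$, and then a number $k$, all depending only on $N$ and the model.

*Step 1: choice of scales.* There are arbitrarily large indices $j_*$ at which $L^jm(L^j)$ attains its running maximum, and these maxima diverge. Put $\gamma_j=L^{5j/4}m(L^j)$. Then $\gamma_{j+1}\le L^{5/4}\gamma_j$, while $\gamma_j\le L^{-k/4}\gamma_{j_*}$ for $j\le j_*-k$. Hence $\gamma_j$ attains its running maximum at least $k/5$ times in $(j_*-k,j_*]$.

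Each such index makes $L^{j-1}$ regular. In particular, $\ell=L^{j_*-1}$ is regular. For fixed $k$, the product $s\,m(s)$ diverges with $j_*$ at all these scales.

Divide this range into blocks of $10N$ indices. At least $k/(100N)$ blocks contain $N$ regular scales. For large $k$, we can select $n$ of them, as far from one another and from $\ell$ as we wish. Apply Lemma 4 in each selected block.

*Step 2: routes.* Take an $\ell$-square $A$ at the origin, and put $\Omega=A[20\ell]\setminus A$ and $\mathcal T=\mathcal T(A,A[20\ell])$. By (8) and regularity,

$$
\mathbb E\,\mathcal T\ge c\,\ell\,m(\ell). \tag{15}
$$

Let $\mathcal R=[-12\ell,12\ell]\times[7\ell,8\ell]$, and abbreviate $p_x=p_x(\ell)$. Let $\partial a$ be the circuit of outermost sites of $a$, and put
$$c_a=\sum_{x\in\partial a}p_x+\frac1h\sum_{x\in a}p_x .$$
A *route* in $\mathcal R$ uses two kinds of step. A lattice step $xy$ costs $p_x+p_y$. A step between any point of $\partial a$ and any point of $\partial b$ is allowed when $w_{ab}>0$ in a selected block, and costs
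$$c_{ab}=I_{ab}+1+c_a+c_b .$$

Let $X$ be the least cost of a route between the two $\ell$-squares at the ends of $\mathcal R$. By Lemma 3 and FKG, with $P$-probability at least $e^{-CX}$ the route yields a lattice path avoiding $\mathcal D$. Such paths along $\mathcal R$ and its three rotations surround $A$. By (4),

$$
\mathcal T\le C(X_1+X_2+X_3+X_4), \tag{16}
$$

where the $X_i$ refer to the four rectangles.

We have $I_{ab}\le Q_a(\ell)+Q_b(\ell)\circ S_a$. Equations (9) and (10) and Lemma 2 therefore give, for each block,

$$
\mathbb E\sum_{a,b\subset\mathcal R}w_{ab}c_{ab}\le C(\ell/h)^2\,[h\,m(\ell)+1]. \tag{17}
$$

Let $\psi(x)$ be the least cost from the left end square to $x$, capped at $X$ and interpolated bilinearly. Put $v=\nabla\psi$ on $\mathcal R$ and $v=0$ elsewhere. Its $L^1$ norm satisfies $\mathbb E\|v\|\le C\ell^2m(\ell)$.

For each block, let $\bar\psi$ be the convolution of $\psi$ with a smooth probability kernel, scaled to have support in a square of side $h/2$. Joining each site of $a$ to $\partial a$ along its row, and averaging, shows that

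$$
|\bar\psi(a)-\bar\psi(b)|\le Cc_{ab}\qquad\text{when }w_{ab}>0 . \tag{18}
$$

*Step 3: good squares.* In each block, consider squares $U$ of side $R$ with centers on $(R/4)\mathbb Z^2$, at distance at least $2R$ from the boundary of $\mathcal R$. Call $U$ *good* if every line within $R/4$ of its center separates the ends of gates in $U$ of total weight at least $cNR/h$.

For a given line, (11) shows that each of the $N$ scales contributes a mean weight of order $(sR/h^2)(h/s)=R/h$. The total is a sum of $O_N(R/h)$ bounded variables with dependence range $14d$. Hoeffding's inequality, applied to independent subclasses, bounds the probability of failure by $C_Ne^{-c_NR/h}$. Lines partition the centers of the small squares in only polynomially many ways. We can thus choose $R/h$ so that $U$ is good with probability as close to one as required.

Goodness has a bounded dependence range in units of $R$. By the Peierls estimate, with probability at least $1-Ce^{-c\ell/R}$, every top-to-bottom chain of squares, diagonal steps included, contains at least $c\ell/R$ good ones. Menger's theorem then supplies $c\ell/R$ disjoint chains of good squares between the two end squares of $\mathcal R$. Taking $\ell/R$ large, we arrange that this holds for all $n$ blocks outside an event of probability $N^{-2}$.

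*Step 4: in most blocks, $\bar\psi$ is locally almost one-dimensional.* For a square $\omega$, write $v(\omega)=\int_\omega v$, and put
$$\mathcal V(r)=r^{-2}\int|v(y+[0,r]^2)|\,dy .$$
This is at most $\|v\|$, and it does not increase when $r$ is replaced by a multiple of itself. Take $h/r$ and $R/h$ to be powers of $L$, and separate the blocks so that each $2R$ divides the next $r$. The nonnegative numbers $\Delta=\mathcal V(r)-\mathcal V(2R)$, one for each block, then sum to at most $\|v\|$.

For a $2R$-square $U'$ divided into $r$-squares $\omega$, put
$$e(U')=\sum_\omega|v(\omega)|-|v(U')| .$$
The integral of $e(U')$ over all positions is $(2R)^2\Delta$. We can therefore choose $U'\supset U[h]$ for each $U$ so that $\sum_Ue(U')\le C\Delta$.

Let $\nu$ be the direction of $v(U')$, chosen arbitrarily if that vector vanishes. The Cauchy–Schwarz inequality gives
$$
\sum_\omega\big|v(\omega)-|v(\omega)|\,\nu\big|\le\sqrt{2\|v\|_{U'}\,e(U')} .
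$$
Replace the smoothing kernel by a constant on each $\omega$. We find that the derivative of $\bar\psi$ on $U$, in any direction with nonnegative $\nu$-component, is at least $-\eta_U/(2R)$, where
$$
\eta_U=\frac{CR}{h^2}\Big(\sqrt{\|v\|_{U'}\,e(U')}+\frac rh\,\|v\|_{U'}\Big).
$$
Consequently the nondecreasing function $f(t)=\sup\{\bar\psi(y):y\in U,\ y\cdot\nu\le t\}$ satisfies $|\bar\psi(y)-f(y\cdot\nu)|\le\eta_U$ on $U$.

*Step 5: the gain.* Let $U$ be good, with center $y$, and let $y'$ be a neighboring center. Integrating the condition of goodness against $df(t)$ gives
$$
\sum_{a,b\in U}w_{ab}\,|f(a\cdot\nu)-f(b\cdot\nu)|\ge\frac{cNR}h\,|f(y'\cdot\nu)-f(y\cdot\nu)| .
$$
The total weight in $U$ is at most $C(R/h)^2$. With (18), this yields
$$
|\bar\psi(y')-\bar\psi(y)|\le\frac{Ch}{NR}\sum_{a,b\in U}w_{ab}c_{ab}+\frac{CR}h\,\eta_U .
$$

Along each chain, $\bar\psi$ rises from 0 to $X$. Summing over the $c\ell/R$ chains gives
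$$
X\le\frac{Ch}{N\ell}\sum_{a,b\subset\mathcal R}w_{ab}c_{ab}+\frac C\ell\Big(\frac Rh\Big)^3\Big(\sqrt{\|v\|\Delta}+\frac rh\,\|v\|\Big).
$$
Now average over the $n$ blocks. The mean of $\sqrt{\|v\|\Delta}$ is at most $\|v\|/\sqrt n$. Choose $h/r$ and $n$ so large that the mean of the last term is at most $\|v\|/(N\ell)$.

On the exceptional event, use the Cauchy–Schwarz inequality with $\|\mathcal T\|_2\le C\ell\,m(\ell)$, which follows from (6) and Lemma 2. Together with (16) and (17), we obtain
$$
\mathbb E\,\mathcal T\le\frac CN\,\ell\,m(\ell)+C_N .
$$
Here $C$ is independent of $N$, and $C_N$ is independent of $j_*$. Taking $N$ large and then $j_*\to\infty$ contradicts (15). ∎

**Proof of Theorem 1.** Consider the two films in $A[20\ell]\setminus A$, where $A$ is an $\ell$-square and $\ell$ is a scale. For $\ell<j\le2\ell$, let $Y_j$ count the sites at distance $j$ from $A$ that are joined to $A$ by positive bonds within $A[j]$. By Lemma 5, its thermal and substrate average is at most $C\ell\,m(\ell)\le C$.

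Condition on everything in $A[j]$. By (2) and FKG, the outer neighbors of these $Y_j$ sites all have $z\le z'$ with probability at least $c^{Y_j}$. In that case no positive path crosses the annulus. Except with probability $C/k$, at least half of the $Y_j$ are at most $k$. Thus, by (4),
$$
\varepsilon_\ell:=\mathbb E\big[1-e^{-\mathcal T(A,A[20\ell])}\big]\le C/k+(1-c^k)^{\ell/2-1}.
$$
Hence $\varepsilon_\ell\to0$.

Tile the plane by $\ell$-squares. For large $r$, a positive path from the origin to distance $r$ crosses at least $cr/\ell$ separated annuli of this shape. These can be selected in at most $C^{r/\ell}$ ways. Given everything outside one annulus, the probability of crossing it is at most $1-e^{-\mathcal T}$, by monotonicity. The substrates in different annuli are independent. Therefore
$$m(r)\le C^{r/\ell}\,\varepsilon_\ell^{\,cr/\ell},$$
where $c$ and $C$ are now absolute. A sufficiently large fixed $\ell$ gives exponential decay. Since $\varepsilon_\ell$ is continuous in $\delta$, the decay is locally uniform.

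By (2), (3) and the Cauchy–Schwarz inequality, the difference in the theorem is at most $Cm(r)^{1/2}$. Every Gibbs state lies between the limits of the $+$ and $-$ states, so uniqueness follows.

Finally, let $\Gamma_r(\delta)=\mathbb E\langle z_0\rangle^+_{\{0\}[r]}$. On a compact interval, $|\Gamma_{r+1}-\Gamma_r|\le Ce^{-cr}$. Up to sign, the $k$th derivative of $\Gamma_r$ is an averaged joint cumulant of $z_0$ with $k$ copies of $\sum z_x$. By (2), it is bounded by $C_kr^{2k}$. The interpolation inequality
$$\|f^{(k)}\|_\infty\le C_k\big(\|f\|_\infty+\|f\|_\infty^{1/2}\|f^{(2k)}\|_\infty^{1/2}\big)$$
shows that $\sum_r(\Gamma_{r+1}-\Gamma_r)$ converges uniformly together with every derivative. ∎

**Proof of Theorem 2.** The defects are not conjugate to the coverage. We therefore combine a version of the argument of Ref. [5] with the observation that a deep vacancy affects the whole film almost uniformly.

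The hard core bounds the density, and the energy of inserting an atom is bounded below. Emptying a corridor of fixed width around a square $B$ of side $l$ thus changes $\log Z$ by $O(l)$. The interactions across the corridor are also $O(l)$, since the potentials decay as $r^{-6}$.

This near-additivity gives the existence of the convex limit of $\mathbb E\log Z$ per unit area. It also shows that
$$G=\log Z(\mu+\varepsilon)-\log Z(\mu-\varepsilon)$$
has oscillation at most $C(l+\varepsilon l^2)$ as a function of the substrate columns in $B$.

Fix a layer $j$ with $0<\pi_j<1$. Let $\eta_x$ be the occupation of $(x,j)$, normalized to mean zero and variance one. We claim that for every $\kappa>0$ there is an $l$ such that each $l$-square $B$ satisfies

$$
\Big|\mathbb E\Big[G\sum_{x\in B}\eta_x\Big]\Big|\le C\kappa\,l^2\qquad\text{whenever }\varepsilon\le1/l . \tag{19}
$$

Let $\zeta$ be a standard Gaussian. Choose a bounded, continuous, odd function $f$ with $\mathbb E[\zeta f(\zeta)]=1$ and $\mathbb E|f(\zeta)|<\kappa$, by supporting it far from the origin. Take sides $l_1\ll\dots\ll l_n=l$, each dividing the next. For an $l_i$-square $b$, put $\sigma_b=l_i^{-1}\sum_{x\in b}\eta_x$. Define $R_i$ by
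$$
\sum_{x\in B}\eta_x=l_i\sum_b\big[f(\sigma_b)-\mathbb Ef(\sigma_b)\big]+l\,R_i .
$$

For large $l_1$, the first term contributes at most $C\kappa l^2$ to (19), by the oscillation bound. The $R_i$ are centered, with variances bounded in terms of $\kappa$. The covariance of $R_i$ and $R_{i'}$ tends to zero as $l_{i'}/l_i\to\infty$. This follows from the bivariate central limit theorem, because $\mathbb E[\zeta(\zeta-f(\zeta))]=0$. For large $n$ and well separated sides, $\|n^{-1}\sum_iR_i\|_2\le\kappa$. Averaging the decomposition over $i$ proves (19).

Now take $j$ very negative. Filling the site $(x,j)$ lowers the reduced energy of the film by an amount $\Psi_x$, with $0\le\Psi_x\le Cj^{-4}$. Hence
$$
\mathbb E[\eta_x\log Z]=\sqrt{\pi_j(1-\pi_j)}\;\big(1+O(j^{-4})\big)\,\mathbb E\langle\Psi_x\rangle .
$$
Summing the $r^{-6}$ tail over the layer shows that, apart from boundary terms, $\sum_x\Psi_x$ equals $\alpha j^{-4}(1+o(1))$ times the number of adsorbed atoms. Here $\alpha>0$ is a constant, and the error is uniform in the configuration as $j\to-\infty$.

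Choose $\mu\pm\varepsilon$ to be points at which the free energy is differentiable. Tile a large volume by $l$-squares and apply (19). The coverage $\Gamma$ then satisfies
$$
\Gamma(\mu+\varepsilon)-\Gamma(\mu-\varepsilon)\le\frac{C\kappa\,j^4}{\sqrt{\pi_j(1-\pi_j)}}+o(1),
$$
where the last term tends to zero as $j\to-\infty$, uniformly in $\varepsilon$. Let $\varepsilon\to0$, then $\kappa\to0$, and finally $j\to-\infty$. The jump at $\mu$ vanishes. ∎

## 4. Summary and conclusions

Within the interface model, the question raised in Ref. [3] about a transition of higher finite order has a negative answer. Random defects remove every discontinuity in the coverage and in all its derivatives. They also leave no pressure below saturation at which the correlation length is infinite. The conclusion covers prewetting and layering transitions alike.

This is compatible with the very steep isotherms of the simulations. As the defects become dilute, the free energy converges uniformly to that of the flat surface. By convexity, the isotherm converges to the flat one at its points of continuity, so the rise can be arbitrarily sharp. The simulated surfaces were periodic, whereas our theorems concern random surfaces of the kind they were designed to represent.

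Several questions remain. Our proof gives no useful estimate of the width of the rise. It does not exclude essential singularities of Griffiths type, which are compatible with infinite differentiability [18]. It also does not treat saturation itself, or defects whose effect is not monotone in the film thickness. For the atomistic model, we have proved only continuity, and only when vacancies can occur at arbitrarily large depth. Smoothness in that model remains open.

## References

[1] J. W. Cahn, J. Chem. Phys. **66**, 3667 (1977); C. Ebner and W. F. Saam, Phys. Rev. Lett. **38**, 1486 (1977).

[2] J. E. Rutledge and P. Taborek, Phys. Rev. Lett. **69**, 937 (1992).

[3] S. Curtarolo, G. Stan, M. W. Cole, M. J. Bojan and W. A. Steele, Phys. Rev. E **59**, 4402 (1999); arXiv:cond-mat/9808299.

[4] Y. Imry and S.-K. Ma, Phys. Rev. Lett. **35**, 1399 (1975).

[5] M. Aizenman and J. Wehr, Commun. Math. Phys. **130**, 489 (1990).

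[6] P. Dario, M. Harel and R. Peled, arXiv:2101.01711.

[7] R. Blossey, T. Kinoshita and J. Dupont-Roc, Physica A **248**, 247 (1998).

[8] S. Chatterjee, Commun. Math. Phys. **362**, 253 (2018).

[9] M. Aizenman and R. Peled, Commun. Math. Phys. **372**, 865 (2019).

[10] J. Ding and J. Xia, Invent. Math. **224**, 999 (2021).

[11] M. Aizenman, M. Harel and R. Peled, J. Stat. Phys. **180**, 304 (2020).

[12] S. Sheffield, *Random Surfaces*, Astérisque **304** (2005), Chapter 8.

[13] R. Lipowsky, Phys. Rev. B **32**, 1731 (1985).

[14] E. I. Dinaburg and A. E. Mazel, J. Stat. Phys. **74**, 533 (1994); F. Cesi and F. Martinelli, J. Stat. Phys. **82**, 823 (1996).

[15] C. M. Fortuin, P. W. Kasteleyn and J. Ginibre, Commun. Math. Phys. **22**, 89 (1971); S. Karlin and Y. Rinott, J. Multivariate Anal. **10**, 467 (1980).

[16] R. G. Edwards and A. D. Sokal, Phys. Rev. D **38**, 2009 (1988).

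[17] H. P. Rosenthal, Israel J. Math. **8**, 273 (1970).

[18] H. von Dreifus, A. Klein and J. F. Perez, Commun. Math. Phys. **170**, 21 (1995).
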